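\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\sep}{sep}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Separation profiles and hyperbolicity]{Separation profiles and hyperbolicity \\ of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
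We show that a finitely presented, virtually torsion-free group is hyperbolic whenever its separation profile is logarithmic or, more generally, of order $\exp(o(\sqrt{\log n}))$. For such groups and in this range, this answers a question of Hume and Mackay. The main step is a splitting theorem which assumes no curvature condition.
\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Schramm, and Tim\'ar \cite{BST} proposed to study an infinite graph through the sizes of the separators of its finite subgraphs. For graphs of bounded degree, the resulting function is monotone under regular maps, up to constants. Its growth is therefore an invariant of a finitely generated group, and does not increase on passing to finitely generated subgroups.

\begin{definition}[Separation profile]
For a finite graph $H$, let $\cut(H)$ be the least size of a set of vertices whose deletion leaves no component with more than $\frac12|V(H)|$ vertices. The \emph{separation profile} of a graph $\Gamma$ is
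$$
\sep_\Gamma(n)=\max\{\cut(H): H\subset\Gamma,\ |V(H)|\le n\}.
$$
For a finitely generated group $G$, we write $\sep_G$ for the profile of a Cayley graph.
\end{definition}

The hyperbolic plane has logarithmic profile \cite{BST}. MacManus and Miraftab \cite{MM} recently extended the upper bound to all hyperbolic planar graphs, and to all hyperbolic apex-minor-free graphs. This paper is about the converse: does a small profile force hyperbolicity?

For graphs it does not. Two horoballs of $\mathbb H^2$ glued along their boundaries form a plane which is not hyperbolic but maps regularly to $\mathbb H^2$. For groups, Hume and Mackay \cite{HM20} proved that a finitely presented group with profile $o(\log n)$ is virtually free. They asked whether a finitely presented group with profile $o(\sqrt n)$ must be hyperbolic, and proved this when the Dehn function is at most quadratic. To our knowledge even the logarithmic case has remained open; compare \cite{MMS}. The difficulty is visible in the glued horoballs: a van Kampen diagram of exponential area can have logarithmic separators. Our main result needs no assumption on the Dehn function.

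\begin{alphtheorem}\label{thm:main}
Let $G$ be a finitely presented, virtually torsion-free group. If $G$ is not hyperbolic, then there exists $c>0$ such that
$$
\sep_G(n)\ge \exp\big(c\sqrt{\log n}\big)
$$
for infinitely many $n$.
\end{alphtheorem}

Call a finitely generated group \emph{sparse} if $\log\sep_G(n)=o(\sqrt{\log n})$, that is, if it satisfies no such lower bound. This includes every group with polylogarithmic profile. We deduce Theorem~\ref{thm:main} from the following splitting theorem.

\begin{alphtheorem}\label{thm:split}
Every one-ended, torsion-free, finitely presented, sparse group splits over an infinite cyclic subgroup.
\end{alphtheorem}

For groups already known to be hyperbolic, Theorem~\ref{thm:split} is due to Lazarovich and Le Coz \cite{LLC} in the logarithmic case. Hume--Mackay \cite{HM25} and Bensaid--Genevois--Tessera \cite{BGT} extended this to all hyperbolic groups with subpolynomial profile. These results rest on local cut points in the Gromov boundary, which is not available to us. The closest result for general finitely presented groups is Papasoglu's theorem \cite{Pap}, which produces a splitting from a separating quasi-line. A small separator need not resemble a line.

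Combining Theorem~\ref{thm:main} with the trichotomy for hyperbolic groups in \cite{HM25}, and with \cite[Thm.~A]{MM}, gives the following.

\begin{alphcor}
Let $G$ be a finitely presented, virtually torsion-free group with polylogarithmic separation profile. Then $G$ is hyperbolic, its boundary has conformal dimension at most $1$, and it is built from finite and Fuchsian groups by finitely many amalgams and HNN extensions over virtually cyclic subgroups. The hypothesis on the profile holds, in particular, if $G$ maps regularly to a bounded-degree, hyperbolic, apex-minor-free graph.
\end{alphcor}

We do not reach the threshold $\sqrt n$ of Hume and Mackay, and we do not treat groups which are not virtually torsion-free. Their question remains open in that generality.

\subsection{Outline}

In \S\ref{sec:cuts} we take minimal separators of large balls and pass to a limit, obtaining subsets of the Poisson boundary. The hypothesis on the profile leaves room for two pigeonhole arguments at once. The first shows that the limiting sets have the combinatorics of the minimum cuts of a finite graph, so that crossing sets are arranged around circles \cite{DKL}. The second gives a $G$-invariant measure on these sets, whose $L^2$-representation is tempered.

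In \S\ref{sec:split} we prove Theorem~\ref{thm:split} by examining how typical cuts meet. If they never cross, then $G$ acts on an $\R$-tree and Rips theory applies. If two cuts cross in a bounded region, then one of their walls is two-ended, and we close it up periodically. Otherwise we find a circle with a non-discrete stabiliser. A Margulis lemma shows that the stabiliser is locally cyclic, and we split $G$ over a subgroup of it.

In \S\ref{sec:access} we show that the splitting process terminates. Here we adapt the argument of Louder and Touikan \cite{LT}, whose theorem assumes a chain condition that we do not know in advance.

\section{Preliminaries}

\subsection{Graphs and groups}

Cyclic groups may be trivial, and splittings are always non-trivial. Given a finitely presented group $G$, we choose a Cayley graph $\Gamma$ such that filling in its triangles gives a simply connected complex. The generating set can be chosen to contain any given element. Write $\B_r$ for the ball of radius $r$ about $1$.

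For $D\subset G$, let $\partial D$ be the set of edges with exactly one endpoint in $D$. Cochains have coefficients in $\Z/2$ and are identified with their supports, so the $1$-cocycles are exactly the sets $\partial D$. Call two edges of a cocycle adjacent if they lie in a common triangle. The resulting connected components are again cocycles, called \emph{tracks}. For $H\le G$, a set of vertices or cells is \emph{$H$-finite} if it lies in finitely many $H$-orbits.

The next lemma follows from the Dvo\v{r}\'ak--Norin bound on tree-width \cite{DN}; see \cite[\S4.2, \S5.1]{MM}.

\begin{lemma}\label{lem:weighted}
Given a probability measure on an $n$-vertex subgraph of $\Gamma$, one can delete at most $15\sep_\Gamma(n)+1$ vertices so that every remaining component has measure at most $\frac12$.
\end{lemma}

\subsection{Small subgroups}

The proof of (1) below uses optimal sets, as in \cite{GLC}.

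\begin{lemma}\label{lem:small}
Let $G$ be torsion-free and sparse.
\begin{enumerate}
\item Every amenable subgroup of $G$ is locally cyclic.
\item For $a\ne1$, the commensurator $E(a)$ of $\langle a\rangle$ is locally cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a non-trivial finitely generated amenable subgroup, with a Cayley graph of degree $q$. Let $\phi(n)=\min\{|\partial F|/|F|: 0<|F|\le n\}$, so that $\phi(n)\to0$. If $\phi(n)<\phi(n/2)$, then a set $F$ attaining $\phi(n)$ has more than $n/2$ points. Delete $k\le\sep(n)$ vertices of $F$ so that all components have at most $n/2$ points. Adding up their boundaries gives $\phi(n/2)(|F|-k)\le|\partial F|+qk$. Hence
$$
\phi(n/2)-\phi(n)\le 4q\sep(n)/n .
$$
Summing over dyadic scales gives $\phi(n)\le n^{-1+o(1)}$. A group which is not virtually cyclic has at least quadratic growth, and so satisfies $\phi(n)\ge cn^{-1/2}$ by \cite{CSC}. Thus our subgroup is virtually cyclic and torsion-free, hence cyclic.

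(2) Suppose a finitely generated subgroup $H$ has a central element $z\ne1$. If $H/\langle z\rangle$ is infinite, lift a geodesic ray in it to a path $(w_j)$. The points $w_jz^i$ then span a half-plane grid, which contradicts sparseness. So $H$ is cyclic.

Now consider the homomorphism $E(a)\to\mathbb Q^*$ sending $g$ to $n/m$ when $ga^mg^{-1}=a^n$. Any finitely many elements of its kernel centralise a common power of $a$, so the kernel is locally cyclic. Thus $E(a)$ is metabelian, and (1) applies.
\end{proof}

It follows that every amenable subgroup containing $a$ lies in $E(a)$, that $gE(a)g^{-1}\cap E(a)=1$ for $g\notin E(a)$, and that $G$ has no Baumslag--Solitar subgroup.

\subsection{Splittings}

We use three known theorems. The first is the annulus theorem of Dunwoody and Swenson \cite{DS}: a one-ended finitely generated group with a two-ended subgroup of codimension one either splits over a two-ended subgroup or is virtually a surface group. We need it in the following form.

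\begin{lemma}\label{lem:annulus}
Let $G$ be one-ended, torsion-free and finitely presented. Let $H\le G$ and $D\subset G$, with $\partial D$ being $H$-finite. Then $G$ splits over $\Z$ in each of the following cases:
\begin{enumerate}
\item $H$ is cyclic, and neither $D$ nor $G\setminus D$ is $H$-finite;
\item $H$ is locally cyclic, and each of $D$ and $G\setminus D$ contains a path which is not $H$-finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some neighbourhood of $H$ has two complementary components which are not $H$-finite. The stabiliser in $H$ of one of them has codimension one, and it is infinite since $G$ is one-ended. Apply \cite{DS}, noting that a torsion-free virtual surface group is a surface group and so also splits over $\Z$.

(2) The cocycle $\partial D$ is the sum of its tracks, so some track separates the two paths. This track is connected and lies in $H\B_r$ for some $r$. It is therefore $C$-finite for the cyclic group $C=\langle H\cap\B_{2r+1}\rangle$, and (1) applies.
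\end{proof}

The second is the extension by Guirardel and Levitt of the Bestvina--Feighn theorem \cite{BF95} to hypostable actions. We state a special case.

\begin{theorem}[\cite{GL}]\label{thm:rips}
Let a finitely presented group $G$ act on an $\R$-tree with no global fixed point. Suppose that $g$ normalises the pointwise stabiliser of an arc $J$ whenever $gJ\cap J$ is a non-degenerate arc. Then $G$ splits over a subgroup which has a normal subgroup fixing an arc, with virtually abelian quotient.
\end{theorem}

The third is the combination theorem \cite{BF92}: the fundamental group of a finite graph of hyperbolic groups with cyclic edge groups is hyperbolic if it has no Baumslag--Solitar subgroup.

\begin{lemma}\label{lem:comb}
Let $G$ be torsion-free, finitely presented, sparse and not hyperbolic. If $G$ acts without inversions on a simplicial tree with cyclic edge stabilisers, then some vertex stabiliser is finitely presented and not hyperbolic.
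\end{lemma}

\begin{proof}
A minimal subtree gives a finite graph of groups. Its vertex groups are finitely presented, since $G$ and the edge groups are. Apply \cite{BF92} and Lemma~\ref{lem:small}.
\end{proof}

\section{Measured cuts from small separators}\label{sec:cuts}

In this section and the next, $G$ is one-ended, torsion-free, finitely presented and sparse. It is non-amenable by Lemma~\ref{lem:small}. Let $q$ be the degree of $\Gamma$. Let $(X_k)$ be simple random walk started at $1$, and let $P$ be its transition operator. By Kesten's theorem, $\theta:=\|P\|<1$ on $\ell^2(G)$.

\subsection{Cuts}

Let $(Y,\nu)$ be the Poisson boundary. A \emph{cut} is a measurable set $A\subset Y$, taken modulo null sets, with $0<\nu(A)<1$. Its \emph{sides} are $A$ and $A^c$. Two cuts \emph{cross} if all four intersections of their sides have positive measure. Otherwise they are \emph{nested}.

A cut $A$ has a harmonic function $h_A(x)=\nu(x^{-1}A)$, and $h_A(X_k)$ converges almost surely to the boundary value $1_A$. We give the set of cuts the metric $\nu(A\triangle B)$. This induces the topology of pointwise convergence of the functions $h_A$, and crossing is an open condition. We often use the Harnack inequality: a positive harmonic function changes by a factor of at most $q$ along an edge. Put
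$$
K_\delta=\{A:\delta\le\nu(A)\le1-\delta\},\qquad W^\delta_A=\{x\in G:\delta\le h_A(x)\le1-\delta\},
$$
and regard $W_A^\delta$ as an induced subgraph of $\Gamma$.

Call a unitary representation $\pi$ \emph{tempered} if, for every finitely supported probability measure $\mu$ on the group, $\|\pi(\mu)\|$ is at most the norm of $\mu$ in the regular representation. By Kesten's theorem, a subgroup which fixes a non-zero vector in a tempered representation is amenable. The aim of this section is the following.

\begin{proposition}\label{prop:measure}
There exist a set $\cC$ of cuts, closed under complements, and a non-zero $G$-invariant Borel measure $\lambda$ on the space of cuts, such that:
\begin{enumerate}
\item $\lambda(K_\delta)<\infty$ for every $\delta>0$;
\item the representation $\pi$ of $G$ on $L^2(\lambda)$ is tempered;
\item there are arbitrarily small $\delta>0$ such that, for almost every $A$, each component of $W_A^\delta$ has at most two ends;
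\item the support of $\lambda$ is contained in $\cC$;
\item if $A,B\in\cC$ cross, then $A\cap B\in\cC$ and $A\triangle B\notin\cC$.
\end{enumerate}
\end{proposition}

\subsection{Minimal separators}

Let $n$ be a large integer; asymptotic notation refers to $n\to\infty$. Put $t=q(15\sep_\Gamma(|\B_{3n^2}|)+1)$. Sparseness gives
$$
\log t=o(n).
$$
For $D\subset G$, let $|D|_r$ be the number of edges of $\partial D$ inside $\B_r$, and let $h_D=P^n1_D$. For $k\le n$, the values of $P^k(I-P)1_D$ on $\B_{2n}$ depend only on the values of $(I-P)1_D$ on $\B_{3n}$. So they have $\ell^2$-norm at most $\theta^k(2|D|_{n^2})^{1/2}$. Consequently, if $|D|_{n^2}=O(t)$, then
\begin{equation}\label{eq:harm}
\|(I-P)h_D\|_{\ell^2(\B_{2n})}=o(1),\qquad \|h_D-1_D\|^2_{\ell^2(\B_{2n})}=O(t).
\end{equation}

Call $D$ \emph{centred} if $\frac1{4q}\le h_D(1)\le1-\frac1{4q}$, and put
$$
m(r)=\min\{|D|_r: D\text{ is centred}\}.
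$$
This is non-decreasing in $r$, and $m(n^2)\ge1$. We also have $m(3n^2)\le t$. To see this, apply Lemma~\ref{lem:weighted} to $\B_{3n^2}$ and the law of $X_n$. The deleted set has measure at most $t\theta^n=o(1)$, so some union of components has measure in $[\frac14,\frac34]$.

Divide $[n^2,3n^2]$ into $n$ intervals of length $2n$. The midpoint $r_n$ of one of them satisfies
\begin{equation}\label{eq:stable}
m(r_n+n)\le t^{1/n}m_n=(1+o(1))m_n,\qquad\text{where } m_n:=m(r_n-n).
\end{equation}
Fix a centred set $D^*_n$ attaining $m(r_n+n)$.

\subsection{The invariant measure}

Write $h=h_{D_n^*}$, $\psi=h(1-h)$ and $Z(s)=\sum_{\B_s}\psi^2$. Then $Z(0)$ is bounded away from $0$, and $Z(n)=O(t)$ by \eqref{eq:harm}. Since $\log t=o(n)$, there are $k_n\to\infty$ and $s\in[k_n,n-k_n]$ with
\begin{equation}\label{eq:window}
Z(s+k_n)\le(1+o(1))Z(s-k_n).
\end{equation}
Write $Z=Z(s)$. We first check that this mass does not concentrate where $\psi$ is small.

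\begin{lemma}\label{lem:tight}
There is $c>0$ such that $\sum_{\B_s}\psi^3\ge cZ$ for all large $n$.
\end{lemma}

\begin{proof}
Let $e=(I-P)h$. Direct expansion gives
$$
(I-P)\psi(x)=\frac1q\sum_{y\sim x}(h(y)-h(x))^2+(1-2h(x))e(x).
$$
For $y\sim x$ we have $h(y)\le q(h(x)+|e(x)|)$, and likewise for $1-h$. Hence $(I-P)\psi\le C(\psi^2+|e|)$, with $C$ depending only on $q$. Put $u=\psi1_{\B_s}$. By \eqref{eq:window} and \eqref{eq:harm},
$$
(1-\theta)Z\le\langle u,(I-P)u\rangle\le\langle u,(I-P)\psi\rangle+o(Z)\le C\sum_{\B_s}\psi^3+o(Z).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Let $G$ act on $[0,1]^G$ by $(gf)(x)=f(g^{-1}x)$, and put $\Psi(f)=f(1)(1-f(1))$. Let $\lambda_n$ be the sum of point masses of size $1/Z$ at the functions $x^{-1}h$, for $x\in\B_s$. Then $\Psi^2\lambda_n$ is a probability measure on a compact space. We pass, for the rest of the proof, to a subsequence along which it converges weakly to some $\sigma$. Define $\lambda=\Psi^{-2}\sigma$ on $\{\Psi>0\}$.

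This measure is non-zero by Lemma~\ref{lem:tight}, finite on each set $\{\Psi\ge\delta\}$, and carried by harmonic functions by \eqref{eq:harm}. Let $F$ be continuous with compact support in $\{\Psi>0\}$, and put $F_n(x)=F(x^{-1}h)$. Then
$$
\int F\,d\lambda=\lim \frac1Z\sum_{\B_s}F_n.
$$
The same formula holds for translates of $F$, since $h$ satisfies the Harnack inequality on $\B_{2n}$ up to $o(1)$. Translating $F$ corresponds to translating $F_n$ on the right. By \eqref{eq:window}, the support of $F_n$ has only $o(Z)$ points within any fixed distance of the sphere of radius $s$. It follows that $\lambda$ is invariant. Applying the right regular representation to $F_n1_{\B_s}$ and passing to the limit gives (2).

By (2), the sum $\sum_k\langle\pi(P)^k1_{\{\Psi\ge\delta\}},1_{\{\Psi\ge\delta\}}\rangle$ is finite for every $\delta$. So for almost every $f$, the walk almost surely visits each set $\{\delta\le f\le1-\delta\}$ finitely often. The boundary values of $f$ are then $0$ and $1$, that is, $f=h_A$ for a cut $A$. We may thus regard $\lambda$ as a measure on cuts, and (1) holds.

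For (3), choose $\delta$ with $\lambda(K_\delta)>0$ and $\lambda\{\nu(A)\in\{\delta,1-\delta\}\}=0$. The graphs induced on $\{x\in\B_s:\delta\le h(x)\le1-\delta\}$ converge locally to the component of $1$ in $W_A^\delta$, where $A$ is drawn from $\lambda$ conditioned on $K_\delta$. Finite subgraphs of $\Gamma$ have separators of at most square-root size, so repeated separation shows that they form a hyperfinite family. The limit is therefore hyperfinite \cite{Sch}, and so has at most two ends almost surely \cite[\S8]{AL}. Invariance extends this to all components.

It remains to define $\cC$. Put $\kappa_n(D)=|D|_{r_n}/m_n$. Say that a sequence $(D_n)$ \emph{represents} $A\subset Y$ if $\kappa_n(D_n)$ is bounded and $h_{D_n}\to h_A$ pointwise. We need two observations.

First, Boolean operations respect representation. This is clear for complements. If $(D_n)$ and $(D_n')$ represent $A$ and $B$, then any limit point of $h_{D_n\cap D_n'}$ is harmonic by \eqref{eq:harm}. It lies between $\max(0,h_A+h_B-1)$ and $\min(h_A,h_B)$, so it equals $h_{A\cap B}$.

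Second, if $(D_n)$ represents a cut $A$, then $\liminf\kappa_n(D_n)\ge1$. Indeed, the Harnack inequality gives an $x$ with $\frac1{2q}\le h_A(x)\le\frac12$. For large $n$ the set $x^{-1}D_n$ is centred, and so $|D_n|_{r_n}\ge m(r_n-|x|)\ge m_n$.

Let $\cC$ consist of the cuts represented by a sequence with $\kappa_n(D_n)\to1$. A cut in the support of $\lambda$ is represented by a sequence $(x_n^{-1}D_n^*)$ with $|x_n|\le n$, so (4) follows from \eqref{eq:stable}.

Let $A,B\in\cC$ cross. Applying $\kappa_n(D\cap D')+\kappa_n(D\cup D')\le\kappa_n(D)+\kappa_n(D')$ to their representatives shows that $A\cap B\in\cC$. Finally, any three subsets of $G$ satisfy
\begin{multline*}
\kappa_n(D\cap D'\setminus D'')+\kappa_n(D\cap D''\setminus D')+\kappa_n(D'\cap D''\setminus D)\\
+\kappa_n(G\setminus(D\cup D'\cup D''))\le\kappa_n(D)+\kappa_n(D')+\kappa_n(D''),
\end{multline*}
as one checks edge by edge. If $A\triangle B$ were in $\cC$, we could apply this to representatives of $A$, $B$ and $A\triangle B$. All four sets on the left would represent cuts, giving $4\le3$. This proves (5).
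\end{proof}

\section{Splittings via measured cuts}\label{sec:split}

Fix $\lambda$ as in Proposition~\ref{prop:measure}. For a cut $A$, put $A^\sharp=\{x\in G:h_A(x)>\frac12\}$, and call $\partial A^\sharp$ the \emph{wall} of $A$. By the Harnack inequality there is $\delta_0>0$, independent of $A$, such that every edge of the wall, and every triangle containing such an edge, lies in $W_A^{\delta_0}$. By the maximum principle, neither $A^\sharp$ nor its complement has a finite component. As $G$ is one-ended, every track of the wall is infinite.

\subsection{Nested cuts}

\begin{lemma}\label{lem:nested}
Let $\lambda'$ be the restriction of $\lambda$ to an invariant Borel set of positive measure. If $(\lambda'\times\lambda')$-almost every pair of cuts is nested, then $G$ splits over $\Z$.
\end{lemma}

\begin{proof}
Crossing is an open condition, so any two cuts $A,B$ in the support of $\lambda'$ are nested. Then $A^\sharp$ and $B^\sharp$ are nested subsets of $G$. For instance, if $A\cup B=Y$ and $B\ne A^c$, then $h_A+h_B>1$ and $A^\sharp\cup B^\sharp=G$. Hence
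$$
\rho(x,y)=\int|1_{A^\sharp}(x)-1_{A^\sharp}(y)|\,d\lambda'(A)
$$
is a $0$-hyperbolic invariant pseudo-metric on $G$. It is finite by Proposition~\ref{prop:measure}(1). It spans an $\R$-tree $T$, on which $G$ acts.

We claim that $\rho$ is unbounded. Let $F(A)=\min(\nu(A),1-\nu(A))$. Fatou's lemma gives $\liminf\mathbb E\,\rho(1,X_k)\ge\int F\,d\lambda'$. If this integral were finite, then invariance would force the superharmonic function $\min(h_A,1-h_A)$ to be harmonic for almost every $A$. This is impossible, as it is bounded, positive, and tends to $0$ along the walk.

Next, suppose a subgroup $L$ fixes an arc. Passing to a subarc, we may assume it has length $\epsilon>0$ and lies in $[x,y]$ for some $x,y\in G$. Define $v\in L^2(\lambda')$ by $v(A)=1_{A^\sharp}(y)-1_{A^\sharp}(x)$. For $g\in L$, polarisation gives
$$
\langle\pi(g)v,v\rangle=\tfrac12\big(\rho(x,gy)+\rho(y,gx)-\rho(x,gx)-\rho(y,gy)\big)\ge\epsilon .
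$$
So the vector of least norm in the closed convex hull of $\pi(L)v$ is non-zero and $L$-invariant. Thus $L$ is amenable, hence locally cyclic.

If an arc $J$ is fixed by some $a\ne1$ and $gJ\cap J$ is non-degenerate, it follows that $g\in E(a)$. So $g$ centralises the stabiliser of $J$. By Theorem~\ref{thm:rips}, $G$ splits over an amenable, hence locally cyclic, subgroup. Being finitely presented, $G$ splits over a finitely generated subgroup of it \cite{Dun}. This subgroup is infinite as $G$ is one-ended.
\end{proof}

\subsection{Transient crossings}

Call a pair of cuts $(A,B)$ \emph{transient} if $W_A^\delta\cap W_B^\delta$ is finite for every $\delta>0$.

\begin{lemma}\label{lem:transient}
If the transient crossing pairs have positive $(\lambda\times\lambda)$-measure, then $G$ splits over $\Z$.
\end{lemma}

\begin{proof}
We first find a two-ended wall. Let $(A,B)$ be a typical transient crossing pair. Only finitely many edges and triangles meet both walls. The four sets into which $A^\sharp$ and $B^\sharp$ divide $G$ are infinite, so they have infinite boundaries. Thus, if $\partial A^\sharp$ has only finitely many edges on one side of $B^\sharp$, then $\partial B^\sharp$ has infinitely many on both sides of $A^\sharp$. Exchanging $A$ and $B$ if necessary, we may assume that $\partial A^\sharp$ has infinitely many edges on both sides of $B^\sharp$.

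All tracks of $\partial A^\sharp$ are infinite, and all but finitely many lie on one side of $B^\sharp$. So each side contains infinitely many edges of a single track. For small $\delta\le\delta_0$, these tracks lie in one component $\Lambda$ of $W_A^\delta$. Only finitely many edges of $\Lambda$ lie in $\partial B^\sharp$. By Proposition~\ref{prop:measure}(3), we may choose $\delta$ so that $\Lambda$ has exactly two ends.

Next we close the wall up. Let $z$ be the part of $\partial A^\sharp$ in $\Lambda$, which is a cocycle. Call $S\subset V(\Lambda)$ a \emph{half} if it is infinite, has infinite complement in $\Lambda$, and has finite edge boundary in $\Lambda$. Let $z_S$ be the set of edges of $z$ with both endpoints in $S$. Its coboundary $dz_S$ is finite.

Given a finite $2$-cochain $c$ and an integer $M$, say that $x\in\Lambda$ has \emph{type} $(c,M)$ if the following hold.
\begin{itemize}
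\item There is a half $S$ with $dz_S=xc$, whose boundary is within distance $M$ of $x$ in $\Lambda$.
\item There are an edge $xy\in z$ and a vertex $y'$, equal or adjacent to $y$, with $h_A(x)\ge\frac12+\frac1M$ and $h_A(y')\le\frac12-\frac1M$.
\end{itemize}
Some type occurs, by harmonicity, and there are countably many types. By Poincar\'e recurrence on the finite measure set $K_\delta$, for almost every $A$, a type which occurs in an infinite component of $W_A^\delta$ occurs there infinitely often.

So there are distinct points $x_0,x_1,\dots$ of one type $(c,M)$, converging to an end of $\Lambda$, whose halves $S_j$ all contain the same end. The cochains $s_j=z_{S_0}+z_{S_j}$ are finite, and $ds_j=x_0c+x_jc$. For all large $k$, the edge $x_ky_k$ lies in $s_j$ once $j$ is large enough.

Put $g=x_1x_0^{-1}$, which has infinite order. The sum $\sum_{i\in\Z}g^is_1$ is a $\langle g\rangle$-finite cocycle, say $\partial D$. By Lemma~\ref{lem:annulus}(1), it suffices to show that neither $D$ nor its complement is $\langle g\rangle$-finite.

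Suppose that $D\subset\langle g\rangle\B_r$, and let $D_+=D\cap\{g^i:i\ge0\}\B_r$. Then $b=\partial D_++\sum_{i\ge0}g^is_1$ is finite, and $db=x_0c$. Hence $s_j+b+x_jx_0^{-1}b$ is a finite cocycle. As $G$ is one-ended, it equals $\partial V_j$ for a finite set $V_j$.

Put $f_j=|h_A-\frac12|1_{V_j}$. All but at most $2|b|$ edges of $\partial V_j$ lie in the wall of $A$. So $f_j\le Pf_j$ except at the endpoints of those edges, and
$$
(1-\theta)\|f_j\|_2^2\le\langle f_j,(I-P)f_j\rangle\le4|b| .
$$
On the other hand, if $x_ky_k\in s_j$, then with boundedly many exceptions $V_j$ contains $x_k$ or $y_k'$, where $f_j\ge1/M$. Thus $\|f_j\|_2\to\infty$, a contradiction.
\end{proof}

\subsection{Necklaces}

A set of cuts is \emph{cross-connected} if the graph joining its crossing pairs is connected and has at least one edge.

\begin{definition}[Necklace]
A \emph{necklace} is a cross-connected Borel set $N$ of cuts with $\lambda(N)>0$, such that for each $g\in G$, either $gN=N$ or no member of $gN$ crosses a member of $N$.
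\end{definition}

For example, every component with an edge in the crossing graph of the support of $\lambda$ is relatively open, and is a necklace. In the next proof the translates of a necklace are treated as a projection system, in the sense of \cite{BBF}.

\begin{lemma}\label{lem:necklace}
If some necklace $N$ has a locally cyclic stabiliser $H$, then $G$ splits over $\Z$.
\end{lemma}

\begin{proof}
Let $N_1\ne N_2$ be translates of $N$, and let $A$ be a side of a cut in $N_1$. Say that $N_2$ \emph{lies in} $A$ if $A^c$ is contained in a side of some $C\in N_2$. The same then holds for every $C'\in N_2$ crossing $C$, and so for every member of $N_2$. It follows that $N_2$ lies in exactly one of $A$ and $A^c$.

For translates $N_2,N_3\ne N_1$, let $d_{N_1}(N_2,N_3)$ be the measure of the set of cuts in $N_1$ which have $N_2$ and $N_3$ on opposite sides. Each $d_{N_1}$ is a pseudo-metric, and we have:
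\begin{enumerate}
\item[(i)] $\sum_{N_1}d_{N_1}(N_2,N_3)<\infty$;
\item[(ii)] if $d_{N_1}(N_2,N_3)>0$, then $d_{N_2}(N_1,N_3)=0$.
\end{enumerate}
For (i), fix a cut in each of $N_2$ and $N_3$. Both sides of a separating cut contain a side of one of these, so all separating cuts lie in one $K_\delta$. Also, distinct translates are disjoint. For (ii), suppose $N_3$ lies in $A$ and $N_2$ lies in $A^c$. Each cut in $N_2$ has a side containing $A$, and both $N_1$ and $N_3$ lie in that side.

There exist $x,y\notin H$ with $d_N(xN,yN)>0$. Indeed, fix $C\in N$, and let $A$ be a side of any cut in $N$. If $xN$ lies in $A^c$, then $h_A(x)\le\max(\nu(C),\nu(C^c))$. But $h_A$ exceeds this bound on arbitrarily large balls, and hence at some $x\notin H$. So some translate lies in each side of each cut in $N$, and we conclude since $G$ is countable.

There is also an element $a$ with $\alpha:=d_N(a^{-1}N,aN)>0$. If neither $x$ nor $y$ has this property, then $d_N(x^{-1}N,yN)>0$. Translating by $x$ and by $y^{-1}$ and using (ii), we get $d_N(xN,xyN)=0=d_N(y^{-1}N,(xy)^{-1}N)$. So $a=xy$ works. For the rest of this proof, enlarge the generating set to contain $a$.

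Give $x,y\in G\setminus H$ the same \emph{colour} if $d_N(xN,yN)=0$, and colour $H$ white. There are at least two non-white colours.

\begin{claim}
Every $x\notin H$ lies on a monochromatic path which is not $H$-finite.
\end{claim}

\begin{proof}
Write $M_k=xa^kN$, so that $d_{M_k}(M_{k-1},M_{k+1})=\alpha$. Inverting $a$ if necessary, we have $d_{M_0}(N,M_1)>0$. By (ii), $d_N(M_0,M_1)=0=d_{M_1}(N,M_0)$, and so $d_{M_1}(N,M_2)=\alpha$. By induction, the vertices $xa^k$ with $k\ge0$ all have one colour.

The same induction with $M_j$ in place of $N$ gives $d_{M_j}(M_{j+1},M_k)=0$, and so $d_{M_j}(N,M_k)=\alpha$, for $0<j<k$. Hence $\sum_{N_1}d_{N_1}(N,M_k)\to\infty$. This sum is finite and depends only on the coset $Hxa^k$.
\end{proof}

By (i), for each $\epsilon>0$ the set of edges $xy$ with $d_N(xN,yN)\ge\epsilon$ is $H$-finite. The set of triangles with three colours is also $H$-finite. Indeed, for a fixed triangle $xyz$, at most one translate $N_1$ puts $xN,yN,zN$ at pairwise positive distances. For if $N_2$ were another, two of the three would be at positive $d_{N_1}$-distance from $N_2$, and hence at $d_{N_2}$-distance $0$ from each other by (ii).

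Suppose two non-white colours appear on an edge, but on no three-coloured triangle. Then the edges joining these two colours form an $H$-finite cocycle. If there is no such pair, then the set of all two-coloured edges is $H$-finite, and we take the boundary of a non-white colour class. In both cases we have an $H$-finite cocycle which contains no monochromatic edge and separates two non-white vertices. The claim and Lemma~\ref{lem:annulus}(2) complete the proof.
\end{proof}

\subsection{A Margulis lemma}

The idea of playing free subgroups near the identity against amenability goes back to Carri\`ere and Ghys \cite{CG}.

\begin{lemma}\label{lem:margulis}
Let $\pi$ be a tempered representation of a countable group $H$. Suppose that, for some $v\ne0$ and $\delta>0$, the set $\{\pi(g)v:\|\pi(g)v-v\|\le4\delta\}$ is precompact. Then there is an amenable subgroup $H'\le H$ such that every sequence $(g_n)$ with $\pi(g_n)\to I$ strongly lies eventually in $H'$.
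\end{lemma}

\begin{proof}
In the closure of the orbit of $v$, closed balls of radius $2\delta$ are compact. Let $O$ be the set of its points which can be reached from $v$ by chains with steps shorter than $\delta$. The infimal length of such chains is a proper metric on $O$, which agrees locally with the norm. So its isometry group is locally compact. Let $L$ be the closure in it of the image of the subgroup of $H$ preserving $O$. Put $U=\{g\in L:\|gv-v\|<\|v\|/10\}$.

By the Gleason--Yamabe theorem \cite{Tao}, there are an open subgroup $L'\le L$ and a compact normal subgroup $M$ of $L'$, contained in $U$, such that $L'/M$ is a connected Lie group. Let $H'$ be the preimage of $L'$. It remains to prove that $H'$ is amenable. The kernel of $H'\to L'/M$ moves $v$ by less than $\|v\|/10$, so it fixes a non-zero vector and is amenable. It thus suffices to show that $L'/M$ is solvable.

Suppose not. The image of $H'$ is dense, so by \cite{BG} it contains a non-abelian free group which is dense modulo the radical. By Auslander's theorem \cite{Aus}, this free group is not discrete. Taking a small element of it and a suitable conjugate, we find free pairs arbitrarily close to the identity in $L'/M$. So there are $a,b\in H'$, mapping into $U$, which freely generate a free group. The average of $\pi(a^{\pm1})$ and $\pi(b^{\pm1})$ then has norm at least $0.99$. In the regular representation this norm is $\sqrt3/2$, a contradiction.
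\end{proof}

\subsection{Deducing Theorem~\ref{thm:split}}

We need the abstract form of the cactus theorem of Dinits, Karzanov and Lomonosov \cite{DKL}; see \cite{FJ}. It concerns a family of proper non-empty subsets of a finite set, closed under complements, which contains the intersection but not the symmetric difference of every crossing pair. Such a family is represented by the minimum cuts of a cactus graph.

By Proposition~\ref{prop:measure}(5), this applies to the closure of any finite cross-connected $F\subset\cC$ under complements and intersections of crossing pairs. Crossing cuts of a cactus lie on a common cycle. Hence \emph{the atoms of $F$ have a cyclic order, unique up to reversal, in which every member of $F$ is an interval.}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
By Lemmas~\ref{lem:nested} and \ref{lem:transient}, we may assume that crossing pairs have positive measure, and that almost none of them is transient. This gives the following recurrence property.
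\begin{enumerate}
\item[(R)] For every Borel set $V$ of crossing pairs, almost every pair in $V$ is sent into $V$ by infinitely many $g\in G$.
\end{enumerate}
Indeed, let $V_k\subset V$ consist of the pairs with at most $k$ such $g$. Then
$$
\int_{V_k}|W_A^\delta\cap W_B^\delta|=\int_{K_\delta\times K_\delta}\sum_{g\in G}1_{V_k}(gA,gB)\le k\lambda(K_\delta)^2 .
$$
So almost every pair in $V_k$ is transient, and $V_k$ is null.

Let $N$ be a component with an edge in the crossing graph of the support of $\lambda$, and let $H$ be its stabiliser. Exhaust a countable dense subset of $N$ by finite cross-connected sets. Lay out their atoms, in their cyclic order, as arcs of $S^1=\R/\Z$ with lengths given by $\nu$. By continuity, every cut in $N$ becomes an arc, and two cuts cross exactly when their endpoints alternate.

By uniqueness of the cyclic orders, each element of $H$ permutes the endpoints, preserving or reversing their cyclic order. It distorts lengths by a bounded factor, by the Harnack inequality. Extending to the closure, and affinely across the gaps, we obtain an action of $H$ on $S^1$ by homeomorphisms. Let $H^+$ be the subgroup preserving orientation. There are two cases.

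\medskip\noindent
\emph{Case 1: for some $\xi\in S^1$, the set $\Phi$ of cuts in $N$ with an endpoint at $\xi$ has positive measure.}

The other endpoint defines a Radon measure on the line $S^1\setminus\{\xi\}$, which is invariant under the stabiliser $H_\xi$. The signed measure of the interval from $x$ to $gx$ gives a homomorphism $H_\xi\cap H^+\to\R$. Its kernel fixes almost every cut in $\Phi$, and so is amenable. Thus $H_\xi$ is amenable, hence locally cyclic.

Each cut lies in $g\Phi$ for at most two cosets $gH_\xi$. Suppose the crossing pairs in $\Phi\times g\Phi$ have positive measure. By (R) and the pigeonhole principle, $H_\xi\cap gH_\xi g^{-1}\ne1$. So $g$ lies in the maximal locally cyclic subgroup $E$ containing $H_\xi$.

If this happens for no $g$, apply Lemma~\ref{lem:nested} to the restriction of $\lambda$ to $G\Phi$. Otherwise, let $\Sigma$ be the support of the restriction of $\lambda$ to $E\Phi$. It contains a crossing pair, and no member of $\Sigma$ crosses a member of $g\Sigma$ for $g\notin E$. So a component with an edge in the crossing graph of $\Sigma$ is a necklace whose stabiliser lies in $E$. Lemma~\ref{lem:necklace} applies.

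\medskip\noindent
\emph{Case 2: there is no such $\xi$.}

By (R), there are a crossing pair $A,B\in N$ and distinct elements $g_n$ with $g_nA\to A$ and $g_nB\to B$. For large $n$ we have $g_n\in H^+$. By Helly's selection theorem, we may assume that $g_n$ converges pointwise to a monotone map $f$ of $S^1$. It fixes the endpoints of $A$ and $B$.

\begin{claim}\label{claim:rigid}
The map $f$ fixes the endpoints of almost every cut in $N$.
\end{claim}

\begin{proof}
Suppose that $f$ fixes two crossing cuts $C,C'$. Let $I,J$ be the closed arcs bounded by the endpoints of $C$, and let $p$ be the endpoint of $C'$ in $I$. For $S$ in the interior of $I$, let $\mu(S)$ be the measure of the set of cuts in $N$ with one endpoint in $S$ and the other in $J$. This is a Radon measure without atoms.

Let $x$ be interior to $I$. The cuts in $N$ joining $g_n[p,x]$ to $g_nJ$ have measure $\mu[p,x]$. Fatou's lemma gives $\mu([p,f(x)))\le\mu[p,x]$. If $f(x)$ lies between $p$ and $x$, then these cuts stay in a fixed $K_\delta$, and dominated convergence gives equality. In either case the interval between $x$ and $f(x)$ is $\mu$-null. Hence $f(x)=x$ for $\mu$-almost every $x$. Exchanging $I$ and $J$, we see that $f$ fixes almost every cut in $N$ which crosses $C$.

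Call a cut in $N$ \emph{good} if $f$ fixes almost every cut in some neighbourhood of it. We have shown that $A$ and $B$ are good. Two crossing good cuts can be approximated by fixed ones, so every cut in $N$ crossing either of them is good. As $N$ is cross-connected, all its members are good.
\end{proof}

Since the $g_n$ preserve $\lambda$, Claim~\ref{claim:rigid} shows that $\pi(g_n)\to I$ strongly on $L^2(N,\lambda)$.

We next verify the hypothesis of Lemma~\ref{lem:margulis} for $H^+$. Record each arc by its initial and terminal points. Choose disjoint closed arcs $I_1,I_2,J_1,J_2$ such that $U_1=I_1\times J_1$ and $U_2=I_2\times J_2$ are neighbourhoods of $A$ and $B$. These sets have positive, finite measure. Put $v=(1_{U_1},1_{U_2})\in L^2(N,\lambda)^2$.

If $\|\pi(g)v-v\|$ is small enough, then $gI_2$ and $gJ_2$ contain the middle thirds of $I_2$ and $J_2$, taken with respect to the marginals of $\lambda|_{U_2}$. These middle thirds are non-degenerate arcs, because the marginals have no atoms. Every cut in $gU_1$ separates them, so $gU_1$ lies in a fixed $K_\delta$. The same argument applies to $gU_2$. The indicators of the sets $(I\times J)\cap K_\delta$, for arcs $I$ and $J$, form a precompact subset of $L^2$, again because the marginals have no atoms.

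Lemma~\ref{lem:margulis} now gives an amenable subgroup $H'\le H^+$. For any $k\in H^+$, both $g_n$ and $kg_nk^{-1}$ lie in $H'$ for large $n$. By Lemma~\ref{lem:small}, $k$ lies in the maximal locally cyclic subgroup containing $H'$. Hence $H^+$, and therefore $H$, is locally cyclic. Lemma~\ref{lem:necklace} completes the proof.
\end{proof}

\section{Hyperbolicity via accessibility}\label{sec:access}

The argument in this section follows the method of stable pairs of Louder and Touikan \cite{LT}, which builds on \cite{Dun,DP}. Lemma~\ref{lem:small} lets us make the action on edges free, and this replaces their chain condition.

\subsection{Models}

\begin{definition}[Model]
A \emph{model} is a pair $(G,X)$ such that:
\begin{enumerate}
\item $G$ is torsion-free, finitely presented, sparse and not hyperbolic;
\item $X$ is a simply connected simplicial complex of dimension at most $2$, on which $G$ acts with cyclic vertex stabilisers and finitely many orbits of triangles.
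\end{enumerate}
\end{definition}

If Theorem~\ref{thm:main} fails, then a model exists. Assume so, and let $\tau$ be the least number of orbits of triangles in any model. Call a model \emph{tight} if it has $\tau$ such orbits and no cut vertex.

To \emph{contract} a set of edges means to identify the endpoints of each of them and take the image simplicial complex. This preserves simple connectivity, since every edge loop in the image lifts after inserting contracted edges. A \emph{block} of $X$ is the subcomplex spanned by a block of its $1$-skeleton.

\begin{lemma}\label{lem:model}
Let $(G,X)$ be a model.
\begin{enumerate}
\item Some block of $X$, together with its stabiliser, is a model with no more orbits of triangles. In particular, tight models exist.
\item If $(G,X)$ is tight, then all links are connected, every edge lies in a triangle, and all edges and triangles have trivial setwise stabilisers.
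\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{lem:comb} to the tree of blocks and cut vertices. Blocks are retracts of $X$, and each triangle lies in exactly one block.

For (2), a vertex with disconnected link in a simply connected complex is a cut vertex. So links are connected. The complex $X$ is not a single vertex or edge, so every edge lies in a triangle.

Suppose an edge $e$ has non-trivial stabiliser, and let $K$ be the component of the graph $Ge$ containing $e$. The stabilisers of the vertices of $K$ are infinite and commensurable, so the stabiliser of $K$ is locally cyclic by Lemma~\ref{lem:small}. It acts cocompactly on the connected graph $K$ with cyclic vertex stabilisers, so it is finitely generated, hence cyclic. Contracting $Ge$ thus gives a model with fewer orbits of triangles, a contradiction. As $G$ is torsion-free, triangles have trivial stabilisers too.
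\end{proof}

\subsection{A sequence of tight models}

Let $(G_0,X_0)$ be tight. Given a tight model $(G_n,X_n)$, we construct the next as follows.

The group $G_n$ is not free, so its Grushko decomposition has one-ended factors. By Theorem~\ref{thm:split}, each of them splits over $\Z$. Refining the decomposition, we obtain a $G_n$-tree $T_n$ with cyclic edge stabilisers, in which no one-ended free factor fixes a vertex.

Choose an equivariant map $f$ from $V(X_n)$ to the vertices and ends of $T_n$, using an end only when the stabiliser of the vertex acts hyperbolically. The stabiliser of an end is (locally cyclic)-by-cyclic, and hence locally cyclic. As edges of $X_n$ have trivial stabilisers, adjacent vertices never map to the same end. So each triangle has a \emph{centre}, the median in $V(T_n)$ of the images of its vertices.

For $u\in V(T_n)$, form $X_n^u$ by contracting every edge whose endpoints map into the same component of $T_n\setminus\{u\}$, ends included. Its triangles are the images of the triangles with centre $u$. The stabiliser of $u$ acts on it with cyclic vertex stabilisers. By Lemmas~\ref{lem:comb} and \ref{lem:model}, for some $u$ there is a block $X_{n+1}$ of $X_n^u$ which, with its stabiliser $G_{n+1}$, is a model.

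Let $\Delta$ be the set of triangles of $X_n$ which map onto triangles of $X_{n+1}$. If $g\Delta$ meets $\Delta$, then $g$ fixes $u$ and preserves the block, so $g\in G_{n+1}$. Thus $\Delta$ has at most $\tau$ orbits under $G_{n+1}$. By minimality it has exactly $\tau$, and $(G_{n+1},X_{n+1})$ is tight. It follows that the $G_n$-translates of $\Delta$ partition the triangles of $X_n$. Since the actions on triangles are free, $\Delta$ maps bijectively to the triangles of $X_{n+1}$.

Put $Z_n=G_0\times_{G_n}X_n$, a disjoint union of copies of $X_n$. We have identified the triangles of all the complexes $Z_n$ with those of $X_0$, equivariantly. Only their gluing depends on $n$. A \emph{wheel} is the set of triangles corresponding to a simple cycle in the link of a vertex, called its \emph{hub}.

\begin{lemma}\label{lem:wheel}
Every wheel in $Z_n$ contains a wheel in $Z_{n+1}$, whose triangles meet the hub in the same corners.
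\end{lemma}

\begin{proof}
We may assume the wheel lies in $X_n$. Let $v$ be its hub and $w_1,\dots,w_k$ its rim. Among the centres of its triangles, choose $u$ so that no centre lies in $[f(v),u)$. If $u\in[f(v),f(w_i)]$, then the centre of $vw_iw_{i+1}$ lies on this segment at or beyond $u$, so $u\in[f(v),f(w_{i+1})]$. Hence $u\in[f(v),f(w_i)]$ for all $i$, and no $w_i$ is identified with $v$ in $X_n^u$.

The rim therefore maps to a non-trivial closed walk in the link of the image of $v$. Distinct triangles with centre $u$ have distinct images, so this walk repeats no edge. It contains a simple cycle. The corresponding wheel lies in one block, which is a translate of $X_{n+1}$.
\end{proof}

\subsection{Deducing Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem fails, and take the sequence constructed above. A \emph{side} is a triangle together with one of its edges. Two sides are \emph{$n$-glued} if they give the same edge of $Z_n$, and \emph{stably glued} if they are $n$-glued for all large $n$.

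Stable gluing is a $G_0$-invariant equivalence relation. As the actions on edges are free, each class meets each orbit of sides at most once. So there are finitely many orbits of stably glued pairs. Fix $n$ such that all stably glued pairs are $k$-glued for every $k\ge n$.

We claim that consecutive triangles in any wheel of $X_n$ are stably glued along their common spoke. Lemma~\ref{lem:wheel} gives a decreasing sequence of wheels, one in each $Z_k$ with $k\ge n$. This sequence is eventually constant, and from then on its gluings do not change. Each triangle of the final wheel is thus stably glued, and hence $n$-glued, along both of its spokes to other triangles of that wheel. So the final wheel is the whole of the original one, and the claim follows.

Call two triangles of $X_n$ equivalent if they are joined by a sequence of stable gluings, and call the equivalence classes \emph{panels}. Form a bipartite graph $\mathcal T$ whose vertices are the panels and the edges of $X_n$. It has one edge for each class of stably glued sides, joining the corresponding panel to the corresponding edge of $X_n$.

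The complement of the vertices in $X_n$ is homotopy equivalent to the incidence graph of triangles and edges, which is connected. It is also homotopy equivalent to the graph in which each triangle is joined to the classes of its sides, and each class to its edge. Collapsing the connected subgraph belonging to each panel gives $\mathcal T$. We obtain a surjection
$$
\pi_1(X_n\setminus V(X_n))\to\pi_1(\mathcal T).
$$
Since $X_n$ is simply connected and its links are connected, the group on the left is normally generated by loops around wheels. By the claim, these loops have trivial image. So $\mathcal T$ is a tree.

The group $G_n$ acts on $\mathcal T$ with trivial edge stabilisers. A one-ended free factor of $G_n$ therefore fixes a vertex of $\mathcal T$, which must be a panel. A panel lies in a single component of $Z_{n+1}$, so this factor is conjugate in $G_n$ into $G_{n+1}$. It then fixes a vertex of $T_n$, contradicting the choice of $T_n$.
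\end{proof}

\end{document}
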